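# Modularity of arithmetic special cycles in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the special cycles of codimension $g$ on an integral model of an orthogonal Shimura variety over $\mathbb Q$, equipped with the Green currents of Garcia and Sankaran, are the coefficients of a non-holomorphic Siegel modular form with values in the arithmetic Chow group. This holds for every $g$ and every even lattice, with no prime inverted. The proof combines Howard's arithmetic adjunction method for improper intersections with a non-holomorphic extension of the Bruinier–Raum convergence theorem.

## 1. Introduction

Let $L$ be an even lattice of signature $(n,2)$ with $n\ge1$, and let $M$ be its GSpin Shimura variety. Put $k=n/2+1$. Kudla [Ku, Problem 4] asked for classes $\widehat{\mathcal Z}(T,\mu,v)$ in the arithmetic Chow group of an integral model of $M$, extending the special cycles, such that
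$$\widehat\phi_g(\tau)=\sum_{T\in \mathrm{Sym}_g(\mathbb Q)}\ \sum_{\mu\in (L^\vee/L)^g}\widehat{\mathcal Z}(T,\mu,v)\,q^T\,\mathfrak e_\mu$$
is a Siegel modular form of weight $k$. Here $\tau\in\mathbb H_g$, $v=\operatorname{Im}\tau$, $q^T=\mathbf e(\operatorname{tr}T\tau)$ and $\mathbf e(z)=e^{2\pi iz}$.

### Previous results

* Kudla, Rapoport and Yang [KRY] solved the problem for Shimura curves.
* For $g=1$ it was solved on Hilbert modular surfaces in [BBK]. Howard and Madapusi Pera [HMP] treated all $n$, after inverting the primes at which $L$ is not maximal. Unitary analogues for divisors are in [BHKRY, Q].
* In the *ordinary* Chow group, modularity for all $g$ is due to W. Zhang [Z] and Bruinier–Raum [BR] on the generic fibre, and to Howard–Madapusi [HM] on regular integral models. Raum [R] treats unitary generic fibres over CM fields.
* With Green currents and $g>1$, Sankaran [Sa] proved that each Fourier–Jacobi coefficient is a Jacobi form, on the generic fibre of a compact Shimura variety over a totally real field. He notes that there is no evident path from this to Siegel modularity.

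The problem for $g>1$ is listed as open in [Li]; see also [BZ].

### The result

Let $\mathcal M$ be the integral model of $M$ over $\mathbb Z$ recalled in §2. Let $\mathcal X$ be any flat quasi-projective $\mathbb Z$-scheme with a morphism to $\mathcal M$ such that $X=\mathcal X_{\mathbb Q}\to M$ is finite étale. We do not assume that $\mathcal X$ is regular.

In §3 we define $\widehat{\mathcal Z}(T,\mu,v)\in\widehat{\mathrm{CH}}^g(\mathcal X)$. The cycle is the refined intersection of $g$ special divisors, as in [HM], and the Green current is that of [GaS].

For a form or current $\mathfrak h$, write $a(\mathfrak h)=(0,\mathfrak h)$. Call an additive map $\lambda:\widehat{\mathrm{CH}}^g(\mathcal X)\to\mathbb C$ *continuous* if $\lambda\circ a$ is a continuous linear functional on smooth forms. Examples are all functionals on $\mathrm{CH}^g(\mathcal X)$, arithmetic degrees on a projective $\mathcal X$, and heights along projective subschemes of a regular $\mathcal X$.

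**Theorem A.** *Let $1\le g\le n+1$ and let $\lambda$ be continuous. Then $\lambda(\widehat\phi_g)$ converges absolutely and locally uniformly on $\mathbb H_g$. Its sum is smooth, and is modular of weight $k$ for the Weil representation of $\mathrm{Mp}_{2g}(\mathbb Z)$ on $\mathbb C[(L^\vee/L)^g]$.*

**Corollary B.** *If $X$ is projective, then in the arithmetic Chow group with complex coefficients*
$$\widehat\phi_g=\sum_{j=1}^m f_j\,\widehat{\mathcal Z}_j+a(\Psi)$$
*coefficient by coefficient. The $\widehat{\mathcal Z}_j$ are fixed classes, the $f_j$ are smooth Siegel modular forms, and $\Psi$ is a smooth Siegel modular form with values in smooth forms on $X(\mathbb C)$.*

One may take for $\mathcal X$ the normalization of $\mathcal M$ in a cover of deep level at two primes. Pushing forward gives the theorem on the stack $\mathcal M$. The case $\lambda\circ a=0$ extends the theorem of [HM] to singular models and all primes.

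As in [HMP, HM], we do not compactify. For non-compact $X$ we make no claim about the boundary, and we do not claim that continuous functionals separate classes.

### Method

In [H], Howard splits an intersection of special cycles into proper and improper parts. He evaluates the improper part by a metrized adjunction isomorphism between a normal bundle and the inverse Hodge bundle. Logarithms at infinity are then matched with vertical intersections.

We apply this idea on every component, horizontal or vertical, of every special cycle (§3). With Borcherds products (§5), it gives the modularity of the Fourier–Jacobi coefficients (§6). To reach Siegel modularity, we remove the non-holomorphic part by solving a $\bar\partial$-equation on the Siegel modular variety (§§4, 7).

## 2. Setting

Write $Q(x)=\frac12(x,x)$, and $Q(x)=(\frac12(x_j,x_l))_{j,l}$ for a tuple. The genus one Weil representation of a lattice or discriminant form $P$ is denoted $\rho_P$. It is normalized so that a positive definite theta series has type $\rho_P$.

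### 2.1. Integral models

Embed $L$ primitively in an even unimodular lattice $L^\diamond$ of signature $(n^\diamond,2)$ with $n^\diamond>n$, and put $\Lambda=L^\perp$. Gluing identifies $L^\vee/L$ with $\Lambda^\vee/\Lambda$, and $\rho_L$ with $\bar\rho_\Lambda$.

Let $\mathcal S$ be the smooth model over $\mathbb Z$ of the Shimura variety of $L^\diamond$, with tautological line bundle $\omega$. Give $\omega$ the metric $|w|^2=|(w,\bar w)|/4\pi$. Let $\widehat\omega$ denote $\omega$ with the metric $\|w\|^2=e^{-\gamma_0}|w|^2$, where $\gamma_0$ is Euler's constant.

A *generalized Cartier divisor* is a finite unramified morphism which is, étale locally on source and target, the inclusion of an effective Cartier divisor. The sum of its branches is a Cartier divisor. We use the following results from [AGHM, §4] and [HMP, §6 and Theorem A].

**(S1)** A connected $\mathcal S$-scheme $S$ has a positive definite even lattice $V(S)$ of special endomorphisms. For $m>0$, the functor $\{u\in V(S):Q(u)=m\}$ is a generalized Cartier divisor on $\mathcal S$.

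**(S2)** On $\mathcal S(\mathbb C)$ there is a local system $\mathbf V$ with fibre $L^\diamond$ such that $\omega\subset\mathbf V\otimes\mathcal O$. A local section $u$ gives a section $s_u=(u,\cdot)$ of $\omega^{-1}$. The branches of the divisors in (S1) are the loci $s_u=0$.

**(S3)** The obstruction to lifting $u$ across a square-zero ideal $I$ lies in $\mathrm{Hom}(\omega,I)$. It is functorial and additive in $u$. It identifies the normal bundle of each divisor in (S1) with $\omega^{-1}$. Over $\mathbb C$, this identification is induced by $s_u$.

**(S4)** Let $N$ be a power of a prime $\ell$. The model $\mathcal S(N)$ attached to $NL^\diamond$ is a finite étale cover of $\mathcal S[1/\ell]$. Over it, the $\ell$-adic realization gives a homomorphism
$$N^{-1}V(S)\to\Delta=N^{-1}L^\diamond/NL^\diamond,\qquad u\mapsto[u].$$
It preserves $Q$ modulo $\mathbb Z$, and $[u]\in N\Delta$ exactly when $u\in V(S)$. Let $\mathcal Z(m,\delta)$ classify the $u$ with $Q(u)=m$ and $[u]=\delta$.

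Let $\sum c(m,\delta)q^m\mathfrak e_\delta$ be weakly holomorphic of weight $1-n^\diamond/2$ and type $\bar\rho_\Delta$, with sufficiently divisible integer coefficients. Then $\omega^{c(0,0)}$ has a rational section $\psi$ on $\mathcal S(N)$ with divisor $\sum_{m>0,\delta}c(-m,\delta)\mathcal Z(m,\delta)$, such that $-\log\|\psi\|^2$ is the regularized theta lift of [B1].

Let $P\neq0$ be a positive definite even lattice. A *$P$-scheme* is an $\mathcal S$-scheme $S$ with an isometric embedding $P\to V(S)$. For $\nu\in P^\vee/P$ put
$$V_\nu(S)=\{x\in V(S)_{\mathbb Q}:\ x\perp P,\ x+\nu\in V(S)\},$$
and define $\mathbf V_\nu\subset\mathbf V_{\mathbb Q}$ on $S(\mathbb C)$ in the same way. Let $\mathcal Z_S(m,\nu)\to S$ classify the $x\in V_\nu$ with $Q(x)=m$. It is empty for $m<0$. For $m\ge0$, adding a nonzero representative of $\nu$ makes it open and closed in the pullback of a divisor from (S1).

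Let $\mathcal M$ be the normalization of $\mathcal S$ in $M$. The special endomorphisms $\Lambda$ on $M$ extend to $\mathcal M$ by (S1) and normality, so $\mathcal X$ is a $\Lambda$-scheme. At primes where $L$ is maximal, this construction gives the model and special divisors of [HMP].

For $T\in\mathrm{Sym}_g(\mathbb Q)$, let $\mathcal Z(T,\mu)\to\mathcal X$ classify tuples with $x_j\in V_{\mu_j}$ and $Q(x)=T$. Its generic fibre $Z(T,\mu)$ is empty or smooth of codimension $\operatorname{rank}T$.

### 2.2. Arithmetic Chow groups

Let $\widehat{\mathrm{CH}}{}^g_D(\mathcal X)$ be generated by pairs $(Z,\mathfrak h)$, where $Z$ is a cycle of dimension $n+1-g$ and $\mathfrak h$ is any complex $(g-1,g-1)$-current on $X(\mathbb C)$. The relations are the pairs $(\operatorname{div}f,-\log|f|^2\delta_W)$, for rational functions $f$ on integral subschemes $W$, together with $a(\operatorname{im}\partial+\operatorname{im}\bar\partial)$.

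The group $\widehat{\mathrm{CH}}^g(\mathcal X)$ consists of the classes whose curvature $dd^c\mathfrak h+\delta_Z$ is smooth. (One can impose the usual reality conditions by averaging.)

For a Hermitian line bundle $\bar{\mathcal L}$ on an integral scheme finite over $\mathcal X$, let $[\bar{\mathcal L}]$ be the pushforward of $(\operatorname{div}s,-\log\|s\|^2)$, for any nonzero rational section $s$. Put $\Omega=c_1(\widehat\omega^{-1})$. The first Chern class of $\widehat\omega^{-1}$ acts on these groups [GS2, §2] by
$$\widehat c\,(W,\mathfrak h)=[\widehat\omega^{-1}|_W]+a(\Omega\wedge\mathfrak h).$$

### 2.3. Green currents

The manifold $X(\mathbb C)$ is locally the Hermitian domain $\mathbb D$ of $L$. For $x\in L_{\mathbb R}^g$ put $s_j=s_{x_j}$. For a symmetric matrix $v$ put
$$R_v(x)=\sum v_{jl}\langle s_j,s_l\rangle,\qquad B_v(x)=\frac{i}{2\pi}\sum v_{jl}\langle\nabla s_j,\nabla s_l\rangle,$$
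using the metric $|\cdot|$ and its Chern connection. We omit $v$ when it is the identity, and we write $B^{[j]}=B^j/j!$. At each point of $\mathbb D$, the quadratic form $2\pi Q+R$ on $L_{\mathbb R}$ is positive definite.

The Kudla–Millson form [KM] is the closed form
$$\varphi(x,v)=e^{-R_v}\sum_{j=0}^gB_v^{[j]}\,\Omega^{g-j}.$$
Let $\delta_x$ be the current of integration over $\mathbb D_x=\{s_1=\dots=s_g=0\}$. For linearly independent $x$, the Garcia–Sankaran current [GaS, §2.6] is
$$\mathfrak g(x,v)=\int_1^\infty e^{-tR_v}\sum_{j=0}^{g-1}(g-j)(tB_v)^{[j]}\,\Omega^{g-1-j}\,\frac{dt}t. \tag{1}$$
It satisfies $dd^c\mathfrak g(x,v)+\delta_x=\varphi(x,v)$.

For a rational tuple $x$ of rank $r<g$, choose a basis $x'$ of the group $\langle x\rangle=\sum\mathbb Zx_j$. Write $x=x'\,{}^t\!A$ and $v'={}^t\!AvA$, and put
$$\mathfrak g(x,v)=\mathfrak g(x',v')\,\Omega^{g-r}-\log\frac{\det v}{\det v'}\ \delta_x\,\Omega^{g-r-1}. \tag{2}$$
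The first term is zero if $r=0$. The second is a $\mathrm{GL}_g(\mathbb Z)$-invariant normalization of the correction used in [KRY, GaS].

Finally, let $\mathfrak g(T,\mu,v)$ be the current $\sum\mathfrak g(x,v)$ on $X(\mathbb C)$, summed over $x_j\in\mathbf V_{\mu_j}$ with $Q(x)=T$. Its convergence is contained in §4.

Throughout, a star denotes deletion of the first index. Thus $x^*=(x_2,\dots,x_g)$, and similarly for $T^*$, $\mu^*$ and $\tau^*$.

## 3. Adjunction and the arithmetic cycles

### 3.1. Adjunction

Call a scheme *good* if it is normal, integral and quasi-projective over $\mathbb Z$, with smooth or empty generic fibre. Let $W$ be a good $P$-scheme.

The strict henselizations of $W$ are domains, so each local equation of $\mathcal Z_W(m,\nu)$ is zero or a non-zero-divisor. Hence
$$\mathcal Z_W(m,\nu)=\mathcal Z_W^{\rm pr}\sqcup\mathcal Z_W^{\rm im}.$$
The proper part $\mathcal Z_W^{\rm pr}$ is a generalized Cartier divisor. The improper part $\mathcal Z_W^{\rm im}$ is finite étale over $W$, of some degree $\iota_W$.

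With $E_1(y)=\int_1^\infty e^{-ty}dt/t$, define for $v>0$
$$G_W(m,\nu,v)=\sum_{\substack{x\in\mathbf V_\nu,\ Q(x)=m\\ s_x\not\equiv0}}E_1(vR(x))-\iota_W\log v,\qquad \bar{\mathcal L}_W(m,\nu,v)=\mathcal O(\mathcal Z_W^{\rm pr})\otimes\widehat\omega^{-\iota_W}.$$
The first tensor factor carries the smooth metric $-\log\|1\|^2=G_W$.

The next lemma is the adjunction principle of [H], in the form it takes in [HMP].

**Lemma 1.** *The formation of $\bar{\mathcal L}_W(m,\nu,v)$ commutes with pullback along any morphism $W'\to W$ of good $P$-schemes. The same holds for the bundles built in this way from the divisors of (S4), under pullback from $\mathcal S(N)$.*

*Proof.* Work étale locally, one branch at a time. Only a branch that is proper on $W$ and improper on $W'$ needs attention. Its line bundle pulls back to its normal bundle, which is $\omega^{-1}$ by (S3). Over $\mathbb C$, this isomorphism is induced by $1\mapsto s_x$. Moreover,
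$$E_1(vR(x))=-\log\|s_x\|^2-\log v+O(R(x)).$$
So the induced metric is that of $\widehat\omega^{-1}$, twisted by $-\log v$. These isomorphisms are canonical, so their tensor product descends. ∎

### 3.2. The classes

We use Fulton's intersection theory over $\mathbb Z$ [F, §§6.6, 20.1]. If $(m,\mu)\ne(0,0)$, the local equations of $\mathcal Z_{\mathcal X}(m,\mu)$ are non-zero-divisors on $X$, and hence on the flat scheme $\mathcal X$. So $\mathcal Z_{\mathcal X}(m,\mu)\to\mathcal X$ is an l.c.i. morphism with normal bundle $\omega^{-1}$, and it has a refined Gysin map. For $(0,0)$ we use the operator $c_1(\omega^{-1})\cap$. All these operators commute.

Apply the $g$ operators attached to $(T_{jj},\mu_j)$ to $[\mathcal X]$. Restrict the result to the open and closed subscheme $\mathcal Z(T,\mu)$ of the fibre product. This defines
$$\mathcal C(T,\mu)\in\mathrm{CH}_{n+1-g}(\mathcal Z(T,\mu)).$$
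For $T>0$ its generic fibre is $[Z(T,\mu)]$, by transversality.

Write $\mathcal C(T^*,\mu^*)=\sum n_W[W]$, where each $W$ is the normalization of an integral subscheme. (For $g=1$ this cycle is $[\mathcal X]$.) Put $\mathcal Z_W=W\times_{\mathcal Z(T^*,\mu^*)}\mathcal Z(T,\mu)$. Compatibility with pushforward and the excess intersection formula give
$$\mathcal C(T,\mu)=\sum_Wn_W\big([\mathcal Z_W^{\rm pr}]+c_1(\omega^{-1})\cap[\mathcal Z_W^{\rm im}]\big). \tag{3}$$

**Lemma 2** (compare [HM]). *For $A\in\mathrm{GL}_g(\mathbb Z)$, the isomorphism $x\mapsto xA$ carries $\mathcal C(T,\mu)$ to $\mathcal C({}^t\!ATA,\mu A)$.*

*Proof.* For permutations this is commutativity. The substitutions $x_1\mapsto\pm x_1+\sum_{j\ge2}a_jx_j$ are isomorphisms over $\mathcal Z(T^*,\mu^*)$, so they preserve (3). Together these generate $\mathrm{GL}_g(\mathbb Z)$. ∎

Call $(T,\mu)$ *regular* if $T>0$ or $Z(T,\mu)=\emptyset$. In that case the rational equivalences defining $\mathrm{CH}_{n+1-g}(\mathcal Z(T,\mu))$ are all vertical. So $\widehat{\mathcal C}(T,\mu)=(\mathcal C(T,\mu),0)$ is well defined in $\widehat{\mathrm{CH}}{}^g_D(\mathcal X)$.

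Any other pair is $\mathrm{GL}_g(\mathbb Z)$-equivalent to $(T'\oplus0_p,(\mu',0))$ with $T'>0$. We then put
$$\widehat{\mathcal C}(T,\mu)=\widehat c^{\,p}\,\widehat{\mathcal C}(T',\mu'). \tag{4}$$
By Lemma 2, $\widehat{\mathcal C}$ is well defined and $\mathrm{GL}_g(\mathbb Z)$-invariant. It follows from the definitions that (4) holds for $(T,\mu)=(T'\oplus0_p,(\mu',0))$ with $(T',\mu')$ arbitrary.

**Definition.** $\ \widehat{\mathcal Z}(T,\mu,v)=\widehat{\mathcal C}(T,\mu)+a(\mathfrak g(T,\mu,v))$.

Its curvature is $\sum_x\varphi(x,v)$, so it lies in $\widehat{\mathrm{CH}}^g(\mathcal X)$.

### 3.3. Improper intersections

Fix a regular pair $(T^*,\mu^*)$ with $\mathcal Z(T^*,\mu^*)\neq\emptyset$. This scheme is a $P$-scheme for
$$P=\Lambda+\sum_{j\ge2}\mathbb Z(x_j+\mu_j).$$
Write $P_{\mathbb Q}=\Lambda_{\mathbb Q}\oplus U$, where $U$ is spanned by $x^*$. Decompose $x_1+\mu_1$ into a vector $\nu\in P^\vee$ and a vector orthogonal to $P$, of norm $m$. This indexes the possible extensions $(T,\mu)$ by pairs $(m,\nu)\in\mathbb Q\times P^\vee/\Lambda$:
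$$\mu_1=\nu_\Lambda,\qquad T_{11}=m+Q(\nu_U),\qquad 2T_{1j}=(\nu_U,x_j). \tag{5}$$
The schemes $W$ in (3) are good, and $\mathcal Z_W=\mathcal Z_W(m,\nu)$. The horizontal ones correspond to the components of $Z(T^*,\mu^*)$ and have $n_W=1$.

For $y>0$ define
$$\kappa(x,y)=\begin{cases}E_1(yR(x_1))&\text{if }x_1\notin\langle x^*\rangle_{\mathbb Q},\\ 2\log[\langle x\rangle:\langle x^*\rangle]-\log y&\text{if }x_1\in\langle x^*\rangle_{\mathbb Q}.\end{cases}$$

**Proposition 3.** *With $x$ running over the tuples of type $(T,\mu)$,*
$$\sum_Wn_W\,[\bar{\mathcal L}_W(m,\nu,y)]=\widehat{\mathcal C}(T,\mu)+a\Big(\sum_x\kappa(x,y)\,\delta_{x^*}\Big).$$

*Proof.* Put $I(W)=(\mathcal Z_W^{\rm pr},0)+\iota_W[\widehat\omega^{-1}|_W]$, and extend $I$ linearly to cycles of dimension $n+2-g$ on $\mathcal Z(T^*,\mu^*)$. On vertical cycles $I$ is a Gysin map, so it respects vertical rational equivalence. The functions $G_W$ account for all of $\kappa$ except the index term. If $(T,\mu)$ is regular, no horizontal $W$ has an improper part, and the claim is (3).

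Otherwise $T^*>0$ and $m=0$. Put $P'=P+\mathbb Z\nu$ and $N=[P':P]$. At a complex point we have $P'/\Lambda\cong\langle x\rangle$, so $P'/\Lambda$ is free and $N=[\langle x\rangle:\langle x^*\rangle]$.

The scheme $\mathcal Z(T,\mu)$ is the closed subscheme of $\mathcal Z(T^*,\mu^*)$ on which the embedding of $P$ extends to $P'$. Let $\mathcal C(P)$ and $\mathcal C(P')$ be the classes attached to bases of $P/\Lambda$ and $P'/\Lambda$. By Lemma 2 the bases do not matter. We must show
$$I(\mathcal C(P))=\widehat c\,(\mathcal C(P'),0)+a(\log N^2\cdot\delta_{Z(T,\mu)}). \tag{6}$$

This is clear if $N=1$. If $N>1$, then since $P'/P$ is cyclic, there is a basis $y_2,\dots,y_g$ of $P'/\Lambda$ such that $Ny_2,y_3,\dots,y_g$ is a basis of $P/\Lambda$. Let $D'$ and $D$ be the special divisors of $y_2$ and $Ny_2$. Multiplication by $N$ is a closed immersion $D'\to D$, and its graph is open and closed in $D'\times_{\mathcal X}D$.

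Write the class attached to $y_3,\dots,y_g$ as a sum of normalized integral schemes $Y$. We prove (6) for the contribution of each $Y$. We always restrict to the open and closed part lying over $\mathcal Z(T^*,\mu^*)$.

Suppose $Y$ is vertical. Then $I(D^![Y])$ is the part of $D'^!D^![Y]=D^!D'^![Y]$ on the graph. The graph maps isomorphically to $D'$, so this part is $c_1(\omega^{-1})\cap D'^![Y]$, as required.

Suppose $Y$ is horizontal. Then $D'_Y\subset D_Y$ are generalized Cartier divisors on $Y$. By additivity in (S3), we can choose their local equations so that $f\equiv Nf'\pmod{f'^2}$. Thus
$$f=f'f'',\qquad f''\equiv N\pmod{f'}.$$
The residual subscheme $D''=\{f''=0\}\subset D_Y$ is a generalized Cartier divisor on $Y$, and
$$[D_Y]=[D'_Y]+[D''],\qquad D''\cap D'_Y=D'_Y\otimes\mathbb Z/N.$$
The normal bundle of $D''$ is trivial on this intersection, because those of $D_Y$ and $D_Y'$ are both $\omega^{-1}$.

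Clearly $I([D'_Y])=\widehat c\,([D'_Y],0)$. Since $D''\cap D'_Y$ is vertical, $I([D''])$ is the part of $D'^![D'']=D''^![D'_Y]$ on that intersection, with zero current. A component $C$ of $D'_Y$ on which $N$ vanishes contributes zero, by triviality of the normal bundle. Any other component contributes
$$(\operatorname{div}_CN,0)=a(\log N^2\cdot\delta_C).$$
Summing over $C$ and $Y$ proves (6). ∎

## 4. The archimedean series

Let $\beta$ be a smooth, closed, compactly supported form of type $(n+1-g,n+1-g)$ on $X(\mathbb C)$. Put
$$\Xi(\tau)=\sum_{T,\mu}\Big(\int_{X(\mathbb C)}\mathfrak g(T,\mu,v)\wedge\beta\Big)q^T\mathfrak e_\mu.$$
This section uses only the complex uniformization, and also applies when $n=0$.

### 4.1. Estimates

Fix a compact set $K\subset\mathbb D$ and a Euclidean norm on $L_{\mathbb R}$. For $x\in(L^\vee)^g$, let $r$ and $r^*$ be the ranks of $x$ and $x^*$.

**Lemma 4.** *There is a constant $C$ such that, for all $x$ and all $t_1,t_2\ge0$,*
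$$\int_Ke^{-t_1R(x)-t_2R(x^*)}\,d\mathrm{vol}\ll(1+|x|)^C(1+t_1)^{r^*-r}(1+t_1+t_2)^{-r^*}.$$

*Proof.* Extend a maximal independent subtuple of $x^*$ to one of $x$. Apply Gram–Schmidt to obtain an orthonormal tuple $y_1,\dots,y_r$. Euclidean Gram determinants of independent lattice vectors are bounded below, so the coefficients are polynomially bounded in $|x|$. Hence
$$R(x)\gg(1+|x|)^{-C}\sum_{j\le r}R(y_j),\qquad R(x^*)\gg(1+|x|)^{-C}\sum_{j\le r^*}R(y_j).$$

The sections attached to independent real vectors form part of a coordinate system at each common zero. By compactness of $K$ and of the set of orthonormal tuples, we get uniformly
$$\mathrm{vol}\{z\in K:R(y_j)\le\epsilon_j\text{ for all }j\}\ll\prod_j\min(1,\epsilon_j).$$
Here one applies the coordinate statement to those $j$ for which $\epsilon_j$ is small. Integrating gives $\int_Ke^{-\sum a_jR(y_j)}\ll\prod(1+a_j)^{-1}$ for $a_j\geq0$, and the lemma follows. ∎

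For $b\ge0$ put $v_b=v+b\operatorname{diag}(0,1,\dots,1)$. In the notation of (2), with $x'=x$ if $r=g$, we have $\mathfrak g(x',v_b')=\sum(r-j-l)I_{j,l}$. The sum is over $j+l\le r-1$ and $l\le r^*$, and
$$I_{j,l}=\int_1^\infty e^{-tR_v(x)-tbR(x^*)}\,(tB_v(x))^{[j]}\,(tbB(x^*))^{[l]}\,\Omega^{r-1-j-l}\,\frac{dt}t.$$

On $K$ we have $|q^{Q(x)}|e^{-R_v(x)}\le e^{-c|x|^2}$, locally uniformly in $\tau$. Apply Lemma 4 to the remaining exponential. After decreasing $c$, the integrand of $q^{Q(x)}I_{j,l}$ with respect to $dt/t$ has $L^1(K)$-norm
$$\ll e^{-c|x|^2}\,t^{-1}\,b^l(1+b)^{-r^*}. \tag{7}$$

Now consider the second term of (2). The mass of $\delta_x$ on $K$ is bounded, and if it is nonzero then $|q^{Q(x)}|\le e^{-c|x|^2}$. The $r\times r$ minors of $A$ are integers of size polynomial in $|x|$. So the Cauchy–Binet formula gives
$$\log\frac{\det v_b}{\det v_b'}=(g-1-r^*)\log(1+b)+O(\log(2+|x|)). \tag{8}$$

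Taking $b=0$ shows that $\Xi$ converges absolutely and locally uniformly. By construction it is invariant, in weight $k$, under the Siegel parabolic subgroup of $\mathrm{Mp}_{2g}(\mathbb Z)$.

### 4.2. The antiholomorphic derivative

**Proposition 5.** *The function $\Xi$ is smooth. The $(0,1)$-form $\bar\partial\Xi$ is modular of weight $k$ for $\mathrm{Mp}_{2g}(\mathbb Z)$, and has polynomial growth on Siegel's fundamental domain.*

*Proof.* Define a one-form in $v$, with values in forms on $\mathbb D$, by
$$\eta(x,v)=e^{-R_v}\sum_{j=0}^{g-1}\big(B_v^{[j]}\,d_v\log\det v-d_vB_v^{[j]}\big)\,\Omega^{g-1-j}.$$
It is equivariant under $\mathrm{GL}_g(\mathbb R)$. Its integral along the ray $\{tv:t\ge1\}$ is (1).

The top power $B_v^{[g]}$ is proportional to $\det v$, so the omitted term $j=g$ is zero. This has two consequences. First, if $v=\operatorname{diag}(v^{(1)},v^{(2)})$ and only $v^{(1)}$ varies, then
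$$\eta(x,v)=\eta(x^{(1)},v^{(1)})\wedge\varphi(x^{(2)},v^{(2)}). \tag{9}$$
Second, in the notation of (2),
$$\eta(x,v)=\eta(x',v')\,\Omega^{g-r}+d_v\log\frac{\det v}{\det v'}\ \varphi(x',v')\,\Omega^{g-r-1}. \tag{10}$$

*Step 1: $d_v\eta$ lies in $\operatorname{im}\partial+\operatorname{im}\bar\partial$.* By equivariance, take $v=1$. It suffices to evaluate $d_v\eta$ on two matrices of rank one. After a rotation, both lie in the upper $2\times2$ block and the first is a multiple of the matrix unit $\epsilon_{11}$. By (9) we may assume $g=2$.

In a unitary frame write $\zeta_j=\nabla s_j$, $B_{jl}=\frac i{2\pi}\zeta_j\wedge\bar\zeta_l$ and $R_{jl}=s_j\bar s_l$. Since $dd^cR_{jl}=B_{jl}-R_{jl}\Omega$, we have
$$\psi_{jl}:=\frac i{2\pi}\,\partial(e^{-R}\,\bar\partial R_{jl})=e^{-R}\big(B_{jl}-R_{jl}\Omega-R_{j1}B_{1l}-R_{j2}B_{2l}\big).$$
Differentiating $\eta=e^{-R_v}\big((\Omega+B_v)\,d_v\log\det v-d_vB_v\big)$ gives
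$$d_v\eta(\epsilon_{11},\epsilon_{22})=e^{-R}\big(B_{11}-B_{22}-R_{11}(\Omega+B_{11})+R_{22}(\Omega+B_{22})\big)=\psi_{11}-\bar\psi_{22},$$
$$d_v\eta(\epsilon_{11},\epsilon_{12}+\epsilon_{21})=e^{-R}\big((R_{11}-1)(B_{12}+B_{21})+(R_{12}+R_{21})(\Omega+B_{22})\big)=-\psi_{12}-\bar\psi_{12}.$$
The primitives are natural in $x$, and they decrease rapidly when $Q(x)$ is fixed. So their sums descend to $X(\mathbb C)$.

*Step 2: the derivative of each coefficient.* We claim that
$$d_v\int\mathfrak g(T,\mu,v)\wedge\beta=-\int\sum_x\eta(x,v)\wedge\beta. \tag{11}$$
Consider the independent tuples first. By Step 1, their contribution to $\int\sum\eta\wedge\beta$ is closed, so it equals $d_v\Pi$ for a function $\Pi$. Their contribution to $\int\mathfrak g\wedge\beta$ is $\lim_{t\to\infty}\Pi(tv)-\Pi(v)$.

The pullback of $\eta$ under $v\mapsto tv$ is $e^{-tR_v}$ times a polynomial in $t$ of degree at most $g-1$. By Lemma 4, $d_v(\Pi(tv))=O(1/t)$ locally uniformly. This proves (11) for the independent tuples.

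Group the dependent tuples by their linear relations, so that $A$ is fixed. Apply the case just proved to $x'$, and compare (2) with (10). The forms $\varphi(x',v')$ may be replaced by $\delta_x$, by the Green equation. This proves (11).

Put $\Theta=\sum_{\mu,x}\eta^{0,1}(x,v)q^{Q(x)}\mathfrak e_\mu$, where $\eta^{0,1}$ is obtained by substituting $\frac i2d\bar\tau$ for $dv$. By (11), $\bar\partial\Xi=-\int\Theta\wedge\beta$ as distributions. The series $\Theta$ is a sum of polynomials times Gaussians, so it is smooth and has polynomial growth. Elliptic regularity shows that $\Xi$ is smooth.

*Step 3: $\Theta$ is modular.* It is the theta series of the Schwartz forms
$$\phi_w(x)=\eta(x,1)(w)\,e^{-2\pi\operatorname{tr}Q(x)},\qquad w\in\mathrm{Sym}_g(\mathbb C)=T^{0,1}_{i}\mathbb H_g.$$
By the theta transformation law, it suffices to show that $w\mapsto\phi_w$ is equivariant for the double cover of $U(g)$, acting on the source by $\det^k\otimes T^{0,1}$. This group is generated by $SO(g)$ and the diagonal torus. Equivariance under $SO(g)$ is clear.

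By (9),
$$\eta(x,1)(\epsilon_{11})=e^{-R(x_1)}\prod_{j\ge2}\varphi(x_j,1),$$
$$\eta(x,1)(\epsilon_{12}+\epsilon_{21})=-e^{-R(x_1)-R(x_2)}(B_{12}+B_{21})\prod_{j\ge3}\varphi(x_j,1).$$
In genus one, the Kudla–Millson form has weight $k$ and the Gaussian has weight $k-2$. The form $\zeta_j$ is linear in the projection of $x_j$ to the positive subspace, so $\zeta_j$ or $\bar\zeta_j$ times the Gaussian has weight $k-1$. The two displayed forms therefore give the weights $(k-2,k,\dots,k)$ and $(k-1,k-1,k,\dots,k)$, as required. ∎

## 5. Divisors on special cycles

Let $W$ be a good $P$-scheme, and put $k_P=(n^\diamond-\operatorname{rank}P)/2+1$. The Siegel theta function
$$\theta_W=v\sum_\nu\sum_{x\in\mathbf V_\nu}e^{-vR(x)}q^{Q(x)}\mathfrak e_\nu$$
on $\mathbb H_1\times W(\mathbb C)$ has weight $k_P-2$ and type $\bar\rho_P$.

Let $M^!$ be the space of weakly holomorphic forms of weight $2-k_P$ and type $\rho_P$. It is spanned by forms $f=\sum c(m,\nu)q^m\mathfrak e_\nu$ with integer coefficients [Mc]. For such an $f$, put
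$$\Phi_W(f)=\int_{\mathcal F_1}\langle f,\theta_W\rangle\,d\mathrm{vol}+\sum_{m,\nu}c(-m,\nu)\,G_W(m,\nu,1).$$
Here $\mathcal F_1$ is the part $v\le1$ of the standard fundamental domain, the measure is hyperbolic, and the pairing is bilinear. This is the regularized theta lift: the sum is the regularized integral over $v\ge1$.

Let $\bar{\mathcal L}_W(f)$ be $\bigotimes_{m\ge0,\nu}\bar{\mathcal L}_W(m,\nu,1)^{c(-m,\nu)}$, with its metric twisted by the remaining terms of $\Phi_W(f)$, which are smooth. In this language, (S4) says that the analogous Hermitian line bundles on $\mathcal S(N)$ are torsion.

**Proposition 6.** *The Hermitian line bundle $\bar{\mathcal L}_W(f)$ is torsion.*

The proof uses theta contraction, as in [B1, Ma], and works away from auxiliary primes, as in [BBK].

*Proof.* Fix a prime $\ell\nmid[P^\vee:P]$, and let $N$ be a power of $\ell$. The discriminant form of $NP$ splits into its $\ell$-part and its prime-to-$\ell$ part:
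$$N^{-1}P^\vee/NP=\Sigma\oplus P^\vee/P,\qquad\Sigma=N^{-1}P/NP.$$
Write $(\sigma(y),\nu(y))$ for the class of $y$. If $\tilde f$ is weakly holomorphic of weight $1-n^\diamond/2$ and type $\bar\rho_\Sigma$, its contraction with the theta series of $NP$ is
$$\sum_{y\in N^{-1}P^\vee}\tilde f_{\sigma(y)}\,q^{Q(y)}\,\mathfrak e_{\nu(y)}\in M^!. \tag{12}$$

*Step 1: as $N$ varies, the forms (12) span $M^!$.* Contraction is a map of algebraic vector bundles on the open modular stack. Fix $\tau$ and $y_0\in P^\vee$. On the fibre at $\tau$, it sends $\mathfrak e_{\sigma(y_0)}$ to
$$\sum_{y\in y_0+NP^\vee}q^{Q(y)}\mathfrak e_y.$$
This tends to $q^{Q(y_0)}\mathfrak e_{y_0}$ as $N\to\infty$. Thus the map is surjective at $\tau$ for large $N$.

By noetherianity, the sum of finitely many of these maps is surjective everywhere. The stack is the quotient of an affine curve by a finite group, so this sum is surjective on global sections.

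Contraction preserves rationality of coefficients. By [Mc], a multiple of $f$ is therefore a sum of forms (12) with $\tilde f$ integral.

*Step 2: the bundle is torsion on $W[1/\ell]$.* We may assume that $f$ is (12). Let $W'$ be a connected component of $W\times_{\mathcal S}\mathcal S(N)$.

Over $W'$, the map $u\mapsto[u]$ embeds the nondegenerate form $\Sigma$ in $\Delta$. Thus $\Delta=\Sigma\oplus\Sigma^\perp$. The module $\Sigma^\perp$ is free over $\mathbb Z/N^2$, and $N\Sigma^\perp$ is a self-dual isotropic subgroup of it. Its characteristic function is invariant under the Weil representation. We may therefore apply (S4) to $\tilde f\otimes1_{N\Sigma^\perp}$.

Pull the resulting torsion bundle back to $W'$ by Lemma 1. The vectors that occur are the $u\in V+N^{-1}P$. They are exactly the sums
$$u=x+y,\qquad y\in N^{-1}P^\vee,\quad x\in V_{\nu(y)}.$$
This expression is unique, and the $\Sigma$-component of $[u]$ is $\sigma(y)$. The same description holds in $\mathbf V$.

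On $W'$ we have $Q(u)=Q(x)+Q(y)$ and $s_u=s_x$. Summing over $y$ therefore replaces $\tilde f$ by $f$ in the proper parts, the improper parts and the theta lift. So the pullback is $\bar{\mathcal L}_{W'}(f)$, which is hence torsion. Take its norm along the finite étale map $W'\to W[1/\ell]$.

*Step 3: gluing.* If $W$ is vertical, choose $\ell$ different from its characteristic. Otherwise use two primes $\ell_1$ and $\ell_2$. Some power of $\bar{\mathcal L}_W(f)$ has a trivialization $s_j$ of norm one over each $W[1/\ell_j]$.

The function $c=s_1/s_2$ has absolute value one on $W(\mathbb C)$. It is therefore an algebraic number, all of whose conjugates have absolute value one. In every embedding, complex conjugation acts on $\mathbb Q(c)$ by $c\mapsto c^{-1}$. By normality, $W$ is a scheme over the ring of integers of $\mathbb Q(c)$.

Let $\mathfrak a$ be the part of the fractional ideal $(c)$ above $\ell_1$. Then $\bar{\mathfrak a}=\mathfrak a^{-1}$. Choose $h>0$ with $\mathfrak a^h=(\alpha)$. The element $c'=\alpha/\bar\alpha$ generates $\mathfrak a^{2h}$ and has all absolute values one. Hence $s_1^{2h}/c'$ is a trivialization of norm one on all of $W$. ∎

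Now let $W$ be one of the schemes of §3.3, so that $W(\mathbb C)$ is empty or a union of components of orthogonal Shimura varieties. Let $\lambda_W$ be an additive function of Hermitian line bundles on $W$. Assume that twisting the metric by a function $\psi$ adds $\int\psi\beta_W$, where $\beta_W$ is a smooth compactly supported form of top degree.

**Proposition 7.** *The series $H_W=\sum_{m,\nu}\lambda_W(\bar{\mathcal L}_W(m,\nu,v))\,q^m\mathfrak e_\nu$ converges and is modular of weight $k_P$ and type $\bar\rho_P$.*

*Proof.* We follow [B2] and [ES]. Write $H_W=h+\xi$, where
$$\xi=\sum_{m,\nu}\Big(\int G_W(m,\nu,v)\beta_W\Big)q^m\mathfrak e_\nu.$$
Then $h$ is a formal series with exponents $m\ge0$ and coefficients independent of $v$. Both series are even in $\nu$.

By §4 in genus one, $\xi$ converges, and $\mathbb L\xi=-\int\theta_W\beta_W$ for the lowering operator $\mathbb L=-2iv^2\partial_{\bar\tau}$.

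Multiply $\xi$ by a cutoff equal to one near the cusp, and extend it to a smooth modular form $\Psi_0$. Then $\mathbb L\Psi_0-\mathbb L\xi$ is modular and vanishes near the cusp. The $H^1$ of a vector bundle on the compact modular curve vanishes once we allow poles of high order at the cusp. So there is a smooth modular form $\Psi$ with $\mathbb L\Psi=\mathbb L\xi$, such that $\Psi-\xi$ is holomorphic on $\mathbb H_1$ and meromorphic at the cusp.

Consider the Laurent series $J=h+\xi-\Psi$, and let $f\in M^!$ be integral. By Stokes' theorem, the constant Fourier coefficient of $\langle f,\Psi\rangle$ at $v=1$ is $\int_{\mathcal F_1}\langle f,\mathbb L\Psi\rangle\,d\mathrm{vol}$. The constant term of $\langle f,J\rangle$ is therefore
$$\sum c(-m,\nu)h(m,\nu)+\int\Phi_W(f)\beta_W=\lambda_W(\bar{\mathcal L}_W(f)).$$
This is zero by Proposition 6.

Apply Serre duality [B2, Theorem 3.1], after clearing the pole of $J$ by a power of the discriminant modular form. It shows that $J$ is a weakly holomorphic modular form. Thus $h$ converges and $H_W=J+\Psi$ is modular. ∎

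## 6. Fourier–Jacobi coefficients

Let $\lambda$ be continuous. Then $\lambda\circ a$ is a closed, compactly supported current $\beta$. We first reduce to the case in which $\beta$ is smooth.

Bott–Chern cohomology is computed by quasi-isomorphic complexes of fine sheaves of forms and of currents [Sc, §4]. The two complexes therefore also have the same cohomology with compact supports. So $\beta=\beta_0+dd^c\alpha$, where $\beta_0$ is smooth and both $\beta_0$ and $\alpha$ have compact support.

The functional $\alpha\circ\text{curvature}$ sends $\widehat\phi_g$ to the pairing of $\alpha$ with the Kudla–Millson theta series, which is smooth and modular [KM]. After subtracting this functional, we may assume that $\beta$ is smooth.

Every cycle has a Green current, unique up to smooth forms and $\operatorname{im}\partial+\operatorname{im}\bar\partial$ [GS1, §§1.2–1.3]. So $\lambda$ extends to $\widehat{\mathrm{CH}}{}^g_D(\mathcal X)$ by $\lambda(a(\mathfrak h))=\int\mathfrak h\wedge\beta$. We obtain
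$$\lambda(\widehat\phi_g)=F+\Xi,\qquad F=\sum_{T\ge0,\ \mu}\lambda(\widehat{\mathcal C}(T,\mu))\,q^T\mathfrak e_\mu.$$
The formal series $F$ is invariant under the Siegel parabolic, by §3.2.

A subscript $T^*$ will denote the part of a series whose lower right block is $T^*$. Embed $\mathrm{Mp}_2(\mathbb Z)$ in $\mathrm{Mp}_{2g}(\mathbb Z)$ using the first index. It acts on $\mathbb C[(L^\vee/L)^g]$ through $\rho_L$ on $\mu_1$.

**Proposition 8.** *For every $T^*$, the series $F_{T^*}$ converges, and $F_{T^*}+\Xi_{T^*}$ is invariant under $\mathrm{Mp}_2(\mathbb Z)$ in weight $k$.*

This is an integral version of the theorem of [Sa]. The reduction to divisors goes back to [Z].

*Proof.* Fix $\mu^*$ as well. The group $\mathrm{GL}_{g-1}(\mathbb Z)$ commutes with $\mathrm{Mp}_2(\mathbb Z)$. We may therefore assume that $(T^*,\mu^*)$ is a regular pair followed by $p\ge0$ zeros.

Let $\xi_b$ be $\Xi_{T^*}$ with $v$ replaced by $v_b$ in the currents. Equivalently,
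$$\xi_b(\tau)=e^{2\pi b\operatorname{tr}T^*}\,\Xi_{T^*}\big(\tau+ib\operatorname{diag}(0,1,\dots,1)\big).$$
This operation commutes with each $\gamma\in\mathrm{Mp}_2(\mathbb Z)$, and it fixes holomorphic functions of index $T^*$. By Proposition 5, $\Xi|\gamma-\Xi$ is holomorphic. Hence
$$\xi_b|\gamma-\xi_b\quad\text{is independent of }b. \tag{13}$$

We claim that, for each $x$, as $b\to\infty$,
$$\mathfrak g(x,v_b)+p\log b\cdot\delta_x\,\Omega^{g-r-1}\longrightarrow\kappa(x,v_{11})\,\delta_{x^*}\,\Omega^p. \tag{14}$$
The second term on the left is omitted when $r=g$. If $\mathbb D_{x^*}$ is empty, the left side tends to zero. Otherwise $x^*$ consists of $r^*=g-1-p$ independent vectors followed by zeros, and $\det v_b\sim v_{11}b^{g-1}$. There are two cases.

* **$r=r^*+1$.** By (7), only $I_{0,r^*}$ survives. The Gaussian forms $e^{-bR(x^*)}(bB(x^*))^{[r^*]}$ converge to $\delta_{x^*}$. On $\mathbb D_{x^*}$ we have $R_v(x)=v_{11}R(x_1)$. So $I_{0,r^*}\to E_1(v_{11}R(x_1))\delta_{x^*}$. Also $\det v_b'\sim v_{11}b^{r^*}$, so the logarithm in (2) is $p\log b+o(1)$.
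* **$r=r^*$.** By (7), every $I_{j,l}$ tends to zero. Now $\det v_b'\sim N^2b^{r^*}$, where $N=[\langle x\rangle:\langle x^*\rangle]$. The logarithm in (2) is $p\log b+\log v_{11}-\log N^2+o(1)$.

This proves (14). By (7) and (8) we may sum it over $x$. We get
$$\xi_b=\xi_\infty-\xi'\log b+o(1),$$
where $\xi_\infty$ is formed from the right side of (14), and $\xi'$ is independent of $b$. Then (13) forces $\xi'|\gamma=\xi'$ and
$$\xi_0|\gamma-\xi_0=\xi_\infty|\gamma-\xi_\infty.$$

It remains to show that $F_{T^*}+\xi_\infty$ is invariant. It is zero if $\mathcal Z(T^*,\mu^*)$ is empty. Otherwise delete the $p$ zeros using (4), and apply Proposition 3. The term $\log N^2$ just found at infinity is the vertical intersection computed there.

Put $\lambda_W(\bar{\mathcal L})=\lambda(\widehat c^{\,p}[\bar{\mathcal L}])$ and $H=\sum n_WH_W$. By Proposition 3 and (5),
$$F_{T^*}+\xi_\infty=\mathbf e(\operatorname{tr}T^*\tau^*)\sum_{\nu\in P^\vee/\Lambda}H_\nu(\tau_{11})\,\mathbf e\Big(Q(\nu_U)\tau_{11}+\sum_{j\ge2}(\nu_U,x_j)\tau_{1j}\Big)\,\mathfrak e_{(\nu_\Lambda,\mu^*)}.$$

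By Proposition 7, $H$ has weight $k_P=k-\frac12\dim U$ and type $\bar\rho_P$. Put $P_0=P\cap U$. Passing to the finite index sublattice $\Lambda\oplus P_0\subset P$ turns $H$ into a form of type $\rho_L\otimes\bar\rho_{P_0}$, supported on $P^\vee$.

The displayed series is the contraction of this form with the Jacobi theta series of $P_0$, which has weight $\frac12\dim U$ and index $T^*$. It is therefore invariant in weight $k$. The same expression, with each $H_W$ replaced by its convergent part $h$, shows that $F_{T^*}$ converges; the two series differ only by the theta series coming from the terms $\log N^2$. ∎

For $g=1$, this proves Theorem A.

## 7. Convergence

We use the following theorem of Bruinier and Raum [BR]. Let $g\ge2$ and $k\in\frac12\mathbb Z$, and let $\rho$ be a representation of $\mathrm{Mp}_{2g}(\mathbb Z)$ with finite image. Suppose that a formal series $\sum_{T\ge0}c(T)q^T$ is invariant under the Siegel parabolic in weight $k$ and type $\rho$. Suppose also that its part of each index $T^*$ converges and is invariant under $\mathrm{Mp}_2(\mathbb Z)$. (Such a series is a *symmetric formal Fourier–Jacobi series of cogenus $g-1$*.) Then it is the expansion of a holomorphic Siegel modular form.

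Here is the non-holomorphic extension we need.

**Theorem 9.** *Let $g$, $k$ and $\rho$ be as above. Let $F=\sum_{T\ge0}c(T)q^T$ be a formal series and $\Xi$ a smooth function on $\mathbb H_g$, both invariant under the Siegel parabolic. Assume:*

1. *$\bar\partial\Xi$ is modular and has polynomial growth on Siegel's fundamental domain;*
2. *for every $T^*$, the series $F_{T^*}$ converges and $F_{T^*}+\Xi_{T^*}$ is invariant under $\mathrm{Mp}_2(\mathbb Z)$.*

*Then $F$ converges absolutely and locally uniformly, and $F+\Xi$ is modular.*

*Proof.* Let $\chi\ne0$ be a scalar Siegel cusp form of level one and even weight $w>g+1-k$. Choose a torsion-free normal subgroup $\Gamma\subset\ker\rho$ of finite index. Since $\chi$ decays exponentially, $\chi\,\bar\partial\Xi$ is a square-integrable $\bar\partial$-closed form on the complete Kähler manifold $\Gamma\backslash\mathbb H_g$.

The line bundle of weight $k+w$ is the canonical bundle tensored with the line bundle of weight $k+w-g-1$. The curvature of the latter is a positive multiple of the Kähler form. The Andreotti–Vesentini–Hörmander theorem [D, Ch. VIII, §§4, 6] therefore gives a $\Gamma$-invariant solution of
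$$\bar\partial G=\chi\,\bar\partial\Xi.$$
It is smooth by ellipticity. After averaging, $G$ is modular for $\mathrm{Mp}_{2g}(\mathbb Z)$.

The function $\chi\Xi-G$ is holomorphic and invariant under the Siegel parabolic. By the Koecher principle, its Fourier expansion is supported on $T\ge0$. Consider the formal series
$$\chi F+(\chi\Xi-G).$$
It is invariant under the Siegel parabolic. Its part of index $T^*$ is
$$\sum_{S^*\ge0}\chi_{S^*}\,(F_{T^*-S^*}+\Xi_{T^*-S^*})-G_{T^*}.$$
Only finitely many terms involve $F$, and the sum involving $\Xi$ converges absolutely. By assumption 2, this expression is invariant under $\mathrm{Mp}_2(\mathbb Z)$. By the Bruinier–Raum theorem, the formal series is a holomorphic modular form. Consequently $\chi F$ converges to a holomorphic function $J_\chi$, and $J_\chi+\chi\Xi$ is modular.

For two choices of $\chi$ we have $\chi'J_\chi=\chi J_{\chi'}$. Cusp forms of large weight have no common zero on $\mathbb H_g$. Thus $J=J_\chi/\chi$ is holomorphic, and $J+\Xi$ is modular.

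By the Koecher principle again, $J$ has an expansion supported on $T\ge0$. Formal series with this support and bounded denominators form an integral domain, as one sees by grading by the trace. So $\chi J=\chi F$ implies that $F$ is the Fourier expansion of $J$. ∎

**Proof of Theorem A.** For $g\ge2$, Propositions 5 and 8 verify the hypotheses of Theorem 9 for $\lambda(\widehat\phi_g)=F+\Xi$. ∎

**Proof of Corollary B.** Choose a Kähler metric on $X(\mathbb C)$. Hodge theory gives a continuous operator $\mathbf G$ on closed $(g,g)$-forms, zero on harmonic forms, such that $\alpha-dd^c\mathbf G\alpha$ is harmonic. Consider the projector
$$\pi=\mathrm{id}-a\circ\mathbf G\circ\text{curvature}.$$
A $dd^c$-closed form is harmonic modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$. Hence $\pi\circ a$ factors continuously through the finite-dimensional space of harmonic forms. In particular, $\lambda\circ\pi$ is continuous for every linear functional $\lambda$.

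By Theorem A, every functional on $\mathrm{CH}^g(\mathcal X)_{\mathbb C}$ sends $\widehat\phi_g$ into a fixed finite-dimensional space of holomorphic modular forms. The special cycles therefore span a finite-dimensional subspace of $\mathrm{CH}^g(\mathcal X)_{\mathbb C}$. Since $\pi\circ a$ has finite rank, the classes $\pi\widehat{\mathcal Z}(T,\mu,v)$ also span a finite-dimensional space.

Choose a basis $\widehat{\mathcal Z}_j$ of that space. By Theorem A, the coordinates $f_j$ of $\pi\widehat\phi_g$ are modular. Finally, $(\mathrm{id}-\pi)\widehat\phi_g=a(\Psi)$, where $\Psi$ is $\mathbf G$ applied to the Kudla–Millson theta series. ∎
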